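\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\ib}{\mathbf{i}}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\we}{\wedge}
\newcommand{\ov}{\overline}
\newcommand{\leaf}[2]{\llbracket #1,#2\rrbracket}
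\newcommand{\ReO}{\operatorname{Re}\Omega}
\newcommand{\ImO}{\operatorname{Im}\Omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Rectifiable special Lagrangian cycles with real coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A constraint on the tangent planes of a rectifiable cycle often forces the cycle to lie on countably many manifolds obeying the same constraint. This holds for split planes (Goldman and Merlet), for positive cycles with complex tangent planes (Siu) and for calibrated cycles with integer multiplicities (Almgren). We show that it fails for calibrated cycles with real multiplicities.

The main result is that every compact Calabi--Yau manifold of complex dimension $n\ge3$ carries rectifiable special Lagrangian cycles which give no mass to any minimal submanifold. These cycles minimize the mass. They approximate every continuous strictly positive cycle, and their classes fill an open cone among the homology classes allowed by the linear obstructions. In particular Siu's theorem has no special Lagrangian counterpart. The main tool is a displacement property: a piece of special Lagrangian submanifold can be moved slightly at an arbitrarily small cost in positivity. The same scheme shows that Alexander's characterization of holomorphic chains is false with real coefficients.
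\end{abstract}

\section{Introduction}

Let $\GG$ be a set of $k$-planes tangent to a Riemannian manifold. We consider rectifiable $k$-chains $T$ with real coefficients. Such a chain is the integration over an oriented $k$-rectifiable set with an integrable real multiplicity. Its mass measure is denoted $\mu_T$, and $T$ is a cycle if $\pt T=0$.

\begin{definition}
The chain $T$ is \emph{tangent to $\GG$} if its approximate tangent plane belongs to $\GG$ at $\mu_T$-almost every point. It is \emph{$\GG$-integrable} if $\mu_T$ is concentrated on countably many $C^1$ submanifolds all of whose tangent planes belong to $\GG$.
\end{definition}

An integrable chain is tangent to $\GG$. The converse is a first order rigidity property, in the terminology of Goldman and Merlet~\cite{GM}. It is known in the following situations.
\begin{enumerate}[(1)]
\item $\GG$ consists of the products of a $k_1$-plane of $\R^{n_1}$ and a $k_2$-plane of $\R^{n_2}$, and $\pt T$ has finite mass. This is the main theorem of~\cite{GM}, and it holds for all coefficient groups.
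\item $\GG$ consists of the complex planes and $T$ is a cycle whose multiplicities are either integers (King~\cite{King}, Harvey and Shiffman~\cite{HS}, Alexander~\cite{Alex}) or positive real numbers (Siu~\cite{Siu}).
\item $T$ is a calibrated cycle with integer multiplicities. This follows from Almgren's regularity theorem~\cite{Alm}.
\end{enumerate}
In view of (1) and of Siu's theorem, one may expect that integrality can be dropped in~(3). This would be a regularity theorem for calibrated real chains. The usual $\eps$-regularity theorem is not available for them (see White~\cite{White}), but the obvious counterexamples are sums of smooth sheets and are integrable. We prove that rigidity fails completely for the special Lagrangian calibration.\medskip

In the article $X$ is a compact connected Calabi--Yau manifold of complex dimension $n\ge3$, with K\"ahler form $\omega$, complex structure $J$ and parallel holomorphic volume form $\Omega$. Flat tori are allowed. We normalize $\Omega$ so that $|\Omega(e_1,\dots,e_n)|=1$ for every unitary basis. The $n$-vector $e_1\we\dots\we e_n$ is \emph{special Lagrangian} if $\Omega(e_1,\dots,e_n)=1$. These are the unit simple $n$-vectors calibrated by $\ReO$, see~\cite{HL}. We denote by $\CC$ the convex cone that they generate and by $\xi_*$ their average under $SU(n)$. We write $\xi\ge\xi'$ for $\xi-\xi'\in\CC$.

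\begin{definition}
An $n$-current of finite mass is \emph{positive} if its orienting $n$-vector lies in $\CC$ almost everywhere. A \emph{strictly positive cycle} is a closed current given by a continuous $n$-vector field $T_0$ such that $T_0\ge c\,\xi_*$ for some $c>0$.
\end{definition}

The parallel field $\xi_*$ is a strictly positive cycle. A positive current satisfies $\M(T)=T(\ReO)$, so a positive cycle minimizes the mass in its real homology class. A rectifiable chain is positive when its oriented tangent planes are special Lagrangian. Our main result is the following.

\begin{theorem}\label{thm_main}
Let $T_0$ be a strictly positive cycle in $X$ and let $\eps>0$. There exists a current $W$ with $\M(W)\le\eps$ such that $T:=T_0+\pt W$ has the following properties.
\begin{enumerate}[(i)]
\item $T$ is a positive rectifiable cycle.
\item $\mu_T(M)=0$ for every real analytic $n$-dimensional submanifold $M\subset X$.
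\end{enumerate}
\end{theorem}

The metric of $X$ is real analytic, hence so are its $C^1$ minimal submanifolds~\cite{Morrey}. Thus $T$ is a mass minimizing rectifiable cycle which shares no piece of positive measure with a minimal submanifold. By~\cite{Alm} it shares none with an area minimizing integral cycle either. Lifting $T$ from a flat torus gives an entire calibrated cycle in $\C^n$ with the same properties, already of dimension $3$ in $\R^6$.

The theorem is also an existence result. The class $\alpha$ of a positive cycle lies in
\[
H:=\{\alpha\in H_n(X,\R):\ \alpha\cap[\omega]=0,\ \langle\alpha,[\ImO]\rangle=0\}.
\]

\begin{corollary}\label{coro_classes}
The classes of the positive rectifiable cycles of $X$ contain a nonempty open cone of $H$.
\end{corollary}

This applies with $\Omega$ replaced by $e^{i\vartheta}\Omega$, for every $\vartheta$. In contrast, the periods of $\Omega$ form a countable set, so nonzero special Lagrangian \emph{integral} cycles can exist for countably many phases only.\medskip

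Siu's theorem says that the superlevel sets of the density of a closed positive current on a complex manifold are analytic sets. Harvey and Lawson have extended a large part of pluripotential theory to calibrations~\cite{HL09}. This particular theorem does not extend.

\begin{theorem}\label{thm_density}
Every special Lagrangian plane of $X$ is tangent to a special Lagrangian disc $D$ with the following property. For every nonnegative $\theta\in C_c^\infty(D)$ there is a positive cycle whose $n$-dimensional density equals $\theta$ on $D$ and vanishes on $X\setminus D$.
\end{theorem}

In particular any compact subset of $D$ is a superlevel set of such a density.\medskip

We also settle the case left aside in~(2), that of real multiplicities of both signs. Teh and Yang~\cite{TY} obtain rigidity in this case when the support of the cycle has locally finite Hausdorff measure. Alexander's theorem removes the support hypothesis for integer multiplicities. For real ones it cannot be removed.

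\begin{theorem}\label{thm_complex}
Let $Z$ be a compact Hermitian manifold, let $1\le p<\dim_\C Z$ and let $\eps>0$. Let $T_0$ be a closed real current of bidimension $(p,p)$ with integrable coefficients. There exists $W$ with $\M(W)\le\eps$ such that $T_0+\pt W$ is a rectifiable cycle with complex tangent planes which gives no mass to any real analytic submanifold of dimension $2p$.
\end{theorem}

\subsection*{Outline of the proof of Theorem~\ref{thm_main}}

We describe the argument in $\C^n=\R^n_x\times\R^n_y$, near the plane $\{y=0\}$. We denote its orientation by $\tau$ and set $r=|y|$.\medskip

\noindent\textit{Step 1. Absorbing the boundary of a sheet (Proposition~\ref{prop_GY}).}
The plane with a nonconstant multiplicity $\theta(x)$ has a boundary. We cancel it by a diffuse current of size $r^{1-n}$, built from a Green function. To leading order this current is tangent to $\CC$ at $\tau$. It becomes positive after adding $a\tau+b\,\xi_*$, provided $b\le a$ and $ab$ is large compared to $r^{2-2n}$. Since $a$ must be integrable, we need a \emph{closed} positive current with $b=r^{-s}$ for some $s>n-2$. The identity~\eqref{Pi} below provides one, because
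\[
n-2<n-2+\frac{n-2}{n-1}\qquad\text{for }n\ge3.
\]

\noindent\textit{Step 2. Displacement (Proposition~\ref{prop_move}).}
There is some room in the exponents. As a result, a sheet with any smooth multiplicity can be moved to a nearby parallel position by adding a boundary whose diffuse part is bounded below by $-\eps\xi_*$.\medskip

\noindent\textit{Step 3. Iteration (Section~\ref{S_main}).}
A definite fraction of a strictly positive current is a superposition of parallel sheets. We move these sheets onto finitely many of them. Then we cut and move each one infinitely many times, so that it becomes a rectifiable staircase. What remains is still strictly positive and has smaller mass, and we repeat the operation.

\subsubsection*{Further remarks}

\noindent(a) The condition $n\ge3$ is sharp, see Section~\ref{S_ex}. The associative, coassociative and Cayley geometries contain special Lagrangian geometry of dimension $3$ or $4$, see~\cite{HL}. Rigidity therefore fails for these calibrations as well.\medskip

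\noindent(b) Several ingredients come from earlier work. The iteration of Step~3 is of the type used in Alberti's Lusin theorem for gradients~\cite{Alberti}, and by Alberti and Marchese~\cite{AM} for flat chains without constraint on the tangent planes. The staircase is a variant of \cite[Example~5]{GM}. The operator $D$ of Section~\ref{S_bd} is, up to duality, the operator $dd^\Lambda$ of Tseng and Yau~\cite{TsY}. The number $(n-2)/(n-1)$ is the critical exponent of Stein and Weiss~\cite{SW} for the subharmonicity of powers of harmonic gradients. Its positivity, that is the failure of subharmonicity of $\log|\nabla u|$ for harmonic $u$ when $n\ge3$, also underlies Wolff's counterexamples~\cite{Wolff}.\medskip

\noindent(c) Real multiplicities are essential. Our results do not produce special Lagrangian submanifolds or algebraic cycles.

\subsubsection*{Organization of the paper}

Section~\ref{S_ex} describes the staircases and the case $n=2$. In Section~\ref{S_cone} we study the cone $\CC$ near one of its generators. Section~\ref{S_bd} constructs the singular boundaries of Step~1, and Section~\ref{S_move} proves the displacement property and Theorem~\ref{thm_density}. The other results are proved in Section~\ref{S_main}.

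\subsubsection*{Conventions and notation}

We denote by $\LL\subset\bigwedge_nTX$ the span of the Lagrangian $n$-vectors. It is the bundle of primitive $n$-vectors, and it is preserved by symplectic linear maps. The \emph{defect} of $\xi\in\LL$ is the number $\ImO(\xi)$, and $\cS\subset\LL$ is the subbundle of the elements with zero defect. Notice that $\CC\subset\cS$.\medskip

\noindent An integrable multivector field is identified with a current by means of the Riemannian volume. In a Darboux chart this volume is the Lebesgue measure. A \emph{field} is an integrable section of $\LL$.\medskip

\noindent The letters $c,C$ denote positive constants which may change from line to line. We fix the exponents
\begin{equation}\label{st}
s:=n-\tfrac53,\qquad t:=n-\tfrac16,\qquad\text{so that}\quad n-2<s<t<n,\quad s+t>2n-2.
\end{equation}

\section{Examples and counterexamples}\label{S_ex}

\textit{Example 1.} Let $(x,y)$ be the coordinates of $\R^k\times\R^l$ and let $\eb:=\pt_{x_1}\we\dots\we\pt_{x_k}$. The set $\{y=\eta\}$ is the \emph{leaf} of \emph{height} $\eta$. For $\theta\in C_c^\infty(\R^k)$ we denote by $\leaf\theta\eta$ the integration over this leaf with multiplicity $\theta$ and orientation $\eb$.

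For $j\ge1$ let $d_j(x):=\lfloor2^jx_1\rfloor \bmod 2$. We fix $\varphi_j\in C^\infty(\R^k,[0,1])$ equal to $d_j$ wherever $\dist(x_1,2^{-j}\Z)\ge4^{-j}$. We consider steps $h_j$ with
\begin{equation}\label{steps}
0<h_j\le8^{-j},\qquad h_{j+1}\le h_j/3.
\end{equation}
Given $\theta\ge0$, a height $\eta$ and a word $\ib=(i_1,\dots,i_j)\in\{0,1\}^j$, we set
\[
\theta_\ib:=\theta\prod_{m\le j}\big(i_m\varphi_m+(1-i_m)(1-\varphi_m)\big),\qquad
\eta_\ib:=\eta+\Big(\sum_{m\le j}i_mh_m,0,\dots,0\Big).
\]
The currents $S_j:=\sum_{\ib\in\{0,1\}^j}\leaf{\theta_\ib}{\eta_\ib}$ satisfy $S_0=\leaf\theta\eta$ and
\begin{equation}\label{increment}
S_j-S_{j-1}=\sum_{\ib\in\{0,1\}^{j-1}}\big(\leaf{\theta_\ib\varphi_j}{\eta_{\ib1}}-\leaf{\theta_\ib\varphi_j}{\eta_\ib}\big).
\end{equation}
They converge weakly to $S:=\theta(x)\,\eb\,dx\otimes\pi_x(dy)$. Here $\pi_x$ is the law of $\eta+(\sum_mi_mh_m,0,\dots,0)$ when the $i_m\in\{0,1\}$ are independent with mean $\varphi_m(x)$. We call $S$ a \emph{staircase}.

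\begin{lemma}\label{lem_stair}
The staircase $S$ is rectifiable and oriented by $\eb$. It gives no mass to any real analytic $k$-dimensional submanifold.
\end{lemma}

\begin{proof}
Let $F_N:=\{x:\dist(x_1,2^{-j}\Z)\ge4^{-j}\text{ for all }j>N\}$. By the Borel--Cantelli lemma these sets exhaust $\R^k$ up to a null set. Over $F_N$, the current $S$ is carried by $2^N$ translates of the graph of $(g,0,\dots,0)$, where $g:=\sum_{j>N}h_jd_j$. Let $x,x'\in F_N$ and let $j>N$ be the first index with $d_j(x)\ne d_j(x')$, if there is one. Then $|x-x'|\ge4^{-j}$, so
\[
|g(x)-g(x')|\le2h_j\le2|x-x'|^{3/2}.
\]
Hence $g$ is Lipschitz on $F_N$ with zero derivative. This proves the first claim.

By~\eqref{steps}, a height determines at most one sequence $(i_m)$. It can be an atom of $\pi_x$ with $x\in F_N$ only if $d_j(x)=i_j$ for all $j>N$. This leaves countably many values of $x_1$, so every leaf is $\mu_S$-negligible. Finally, let $M$ be a connected analytic $k$-manifold with $\mu_S(M)>0$. Its tangent plane is that of the leaves on a set of positive measure. By analyticity $dy=0$ on $M$, so $M$ lies in a leaf. This is a contradiction.
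\end{proof}

By the theorem of~\cite{GM}, a nonzero staircase has a boundary of infinite mass. The cycles of Theorem~\ref{thm_main} are countable sums of staircases, written in various charts, whose boundaries cancel.\bigskip

\noindent\textit{Example 2.} When $n=2$, the form $\ReO$ is the K\"ahler form of another complex structure on $X$, and the positive cycles are its closed positive $(1,1)$-currents. A rectifiable one has positive density almost everywhere. By~\cite{Siu} it is a countable sum of complex curves with constant multiplicities. Theorems~\ref{thm_main} and~\ref{thm_density} are thus false for $n=2$.

\section{The special Lagrangian cone}\label{S_cone}

In this section we work in $\C^n$ with its standard basis $(e_i)$. We set $f_i:=Je_i$ and $\tau:=e_1\we\dots\we e_n$. For a real symmetric matrix $A$ we write
\[
\xi(A):=\bigwedge_{i=1}^n\Big(e_i+\sum_jA_{ij}f_j\Big)=\tau+\xi_1(A)+\dots+\xi_n(A),
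\]
with $\xi_j$ homogeneous of degree $j$. The coefficients of $\xi_j(A)$ are minors of $A$, so they are affine along rank-one lines. The $\xi(A)$'s span $\LL$, because graphs are dense among Lagrangian planes. We set
\[
\beta_j:=\xi_j(I),\qquad\FF:=\R\tau+\{\xi_1(A):A\text{ symmetric}\}.
\]
The space $\FF$ consists of the elements of $\LL$ with at most one factor $f_i$ in each term. It depends only on $\omega$ and on the plane of $\tau$.

We have $\Omega(\xi(A))=\det(I+iA)$. Hence $\xi_1(A)$ has defect $\tr A$, and $\xi_2(A)\in\cS$. By the implicit function theorem, for small traceless $A$,
\begin{equation}\label{ift}
\xi(\widetilde A)\in\CC\qquad\text{for some }\widetilde A=A+O(|A|^3).
\end{equation}

For $Q$ symmetric, let $N_Q$ be the derivation of the exterior algebra defined by $e_j\mapsto0$ and $f_j\mapsto\sum_iQ_{ij}e_i$. For $K\subset\{1,\dots,n\}$, let $\tau_K$ be obtained from $\tau$ by substituting $f_i$ for $e_i$ when $i\in K$. If $Q$ is diagonal with entries $q_l$, then $N_Q\beta_j=\sum_{|K|=j-1}(\sum_{l\notin K}q_l)\,\tau_K$. By rotation we get, for all $Q$,
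\begin{equation}\label{N12}
N_Q\beta_1=(\tr Q)\,\tau,\qquad\qquad N_Q\beta_2=\xi_1\big((\tr Q)I-Q\big),
\end{equation}
and for every unit vector $\nu\in\R^n$,
\begin{equation}\label{Pi}
\Pi_\nu:=-N_{I-s\nu\otimes\nu}\,\beta_3=\frac sn\,\xi_2(I-n\,\nu\otimes\nu)-\Big(n-2-\frac{s(n-1)}n\Big)\beta_2 .
\end{equation}
Indeed, for $\nu=e_1$ both sides are combinations of the $\tau_K$'s with $|K|=2$. The coefficient is $2-n$ if $1\in K$ and $s+2-n$ otherwise. The last bracket in~\eqref{Pi} equals $(2n-5)/(3n)$. It is \emph{positive} because $n\ge3$.

\begin{lemma}\label{lem_support}
Let $\lambda$ be a linear form on $\LL$ with $\lambda\ge0$ on $\CC$ and $\lambda(\tau)=0$. Then $\lambda(\xi_2(A))\ge0$ for every traceless $A$, and $\lambda(\beta_2)\le0$. If $\lambda(\beta_2)=0$, then $\lambda$ is a multiple of $\ImO$.
\end{lemma}

\begin{proof}
Let $\lambda_j:=\lambda\circ\xi_j$. By~\eqref{ift}, $\lambda_1$ vanishes on traceless matrices. Subtracting a multiple of $\ImO$, which does not change $\lambda_2$, we may assume that $\lambda_1=0$.

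Let $j\ge2$ and assume $\lambda_1=\dots=\lambda_{j-1}=0$. By~\eqref{ift} again, $\lambda_j\ge0$ on traceless matrices. The average of $\lambda_j$ under conjugation by $SO(n)$ is a symmetric multi-affine polynomial of the eigenvalues, homogeneous of degree $j$. It is therefore $c_j\sigma_j$, where $\sigma_j$ is the elementary symmetric function and $\binom njc_j=\lambda(\beta_j)$. On traceless matrices $\sigma_2=-|A|^2/2$, so $c_2\le0$. For $j\ge3$, a traceless matrix of rank $j$ may have one or two negative eigenvalues. So $\sigma_j$ changes sign on traceless matrices and $c_j=0$.

If $c_j=0$, then $\lambda_j$ vanishes on traceless matrices, so $\lambda_j(A)=(\tr A)\,q(A)$ for some polynomial $q$. Along a line $A+\R\,v\otimes v$, the function $\lambda_j$ is affine and the trace is not constant. Thus $q$ is constant along these lines, hence constant. Being homogeneous of degree $j-1\ge1$, it is zero. The lemma follows by induction on $j$.
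\end{proof}

Applying the lemma to $\pm\lambda$, we see that $\CC$ spans $\cS$. A linear form which is nonnegative on $\CC$ and zero at $\xi_*$ vanishes on $\CC$. Hence $\xi_*$ is interior to $\CC$ in $\cS$, that is,
\begin{equation}\label{interior}
\xi\ge-C|\xi|\,\xi_*\qquad\text{for every }\xi\in\cS.
\end{equation}

\begin{lemma}\label{lem_cone}
There exist $\Lambda,c_0>0$, depending only on $n$, with the following properties.
\begin{enumerate}[(i)]
\item $\Lambda\tau+\Pi_\nu\ge c_0\,\xi_*$ for every unit vector $\nu$.
\item Let $0<b\le a$, $v\in\FF$ and $w\in\LL$. If $v+w\in\cS$, $|v|\le c_0\sqrt{ab}$ and $|w|\le c_0b$, then $a\tau+b\,\xi_*+v+w\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By rotation we may fix $\nu$. It suffices to show that $\Lambda\tau+\Pi_\nu$ is interior to $\CC$ for some $\Lambda$. Otherwise there are unit linear forms $\lambda^j$ on $\cS$, nonnegative on $\CC$, with $\lambda^j(j\tau+\Pi_\nu)\le0$. A limit point $\lambda$ satisfies $\lambda(\tau)=0$ and $\lambda(\Pi_\nu)\le0$. We extend it to $\LL$. It is not a multiple of $\ImO$, so Lemma~\ref{lem_support} and~\eqref{Pi} give $\lambda(\Pi_\nu)>0$, a contradiction.\smallskip

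(ii) We write $v=v_0\tau+\xi_1(A)+v_1\beta_1$ with $A$ traceless. We have $|v_0|+|A|\le Cc_0\sqrt{ab}\le Cc_0a$. Moreover $nv_1=-\ImO(w)$, so $|v_1|\le Cc_0b$. Let $\widetilde A$ be given by~\eqref{ift} applied to $2A/a$. Then
\[
a\tau+v+w=\tfrac a2\,\xi(\widetilde A)+\big(\tfrac a2+v_0\big)\tau+\xi',
\]
with $\xi'\in\cS$ and $|\xi'|\le C(|A|^2/a+c_0b)\le Cc_0b$. For $c_0$ small the first two terms lie in $\CC$, and $\xi'\ge-b\,\xi_*$ by~\eqref{interior}.
\end{proof}

\section{Special Lagrangian boundaries}\label{S_bd}

The aim of this section is to construct boundaries with values in $\cS$ and with a prescribed singularity along a special Lagrangian disc. We first produce boundaries with values in $\LL$ and then correct their defect.

\subsection{Hamiltonian boundaries}

Let $H_u=-J\nabla u$ be the Hamiltonian vector field of a function $u$. Let $\beta$ be a section of $\LL$ which is either constant in a Darboux chart or parallel. Let $\nabla$ be the flat connection of the chart in the first case and the Levi-Civita connection in the second. The boundary of a multivector field is minus its divergence, and $H_u$ is divergence free. Hence
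\begin{equation}\label{ham}
\pt(H_u\we\beta)=(\nabla H_u)\cdot\beta,
\end{equation}
where the endomorphism $\nabla H_u$ acts as a derivation. This endomorphism is infinitesimally symplectic, so~\eqref{ham} takes values in $\LL$.

If $e_1\we\dots\we e_n$ is special Lagrangian, the defect of $(\nabla H_u)\cdot(e_1\we\dots\we e_n)$ is $\sum_i\langle\nabla_{e_i}H_u,Je_i\rangle=-\sum_i\nabla^2u(e_i,e_i)$. Averaging over $SU(n)$ we obtain
\begin{equation}\label{laplace}
\ImO\big(\pt(H_u\we\xi_*)\big)=-\tfrac12\Delta u.
\end{equation}

\subsection{Foliated charts}

\begin{lemma}\label{lem_chart}
Let $\tau_p$ be a special Lagrangian $n$-vector at $p\in X$. There is a real analytic Darboux chart $(x,y)$ centered at $p$ whose leaves, oriented by $\eb$, are special Lagrangian, and such that $\eb=\tau_p$ at $p$.
\end{lemma}

\begin{proof}
Write $\tau_p=e_1\we\dots\we e_n$ with $(e_i)$ unitary. Take an analytic Darboux chart $(x',y')$ centered at $p$ whose frame at $p$ is $(e_i,Je_i)$. A graph $y'=\nabla g(x')$ is Lagrangian. The vanishing of $\ImO$ on it is an analytic equation $F(x',\nabla g,\nabla^2g)=0$, with $F(0,0,A)=\operatorname{Im}\det(I+iA)$. Near the origin this equation can be solved for $\pt_{x_1'}^2g$. The Cauchy--Kovalevskaya theorem gives a solution $g(x',y)$, analytic in the parameter $y$, such that
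\[
g=\sum_{i\ge2}x_i'y_i,\qquad\pt_{x_1'}g=y_1\qquad\text{on }\{x_1'=0\}.
\]
At the origin $\pt^2_{x'}g=0$ and $\pt_{x'}\pt_yg=I$. Hence $g$ generates a symplectic change of coordinates through $y'=\pt_{x'}g$ and $x=\pt_yg$. The new leaves are the graphs of $\pt_{x'}g(\cdot,y)$.
\end{proof}

We call such a chart \emph{foliated}, and we fix one until the end of Section~\ref{S_move}. We take $\varrho>0$ such that it contains $\ov B_{2\varrho}\times\ov B_{2\varrho}$, and we call $B\times B$ its \emph{box}, where $B:=B_\varrho$. Heights $\eta$ range over $\ov B$, and all the estimates below are uniform in $\eta$.

We choose a smooth oriented orthonormal frame $(e_i)$ of the leaves. It identifies each tangent space with the model of Section~\ref{S_cone}, and so defines sections $\tau$, $\beta_j$ and $\Pi_\nu$. The spaces $\LL$ and $\FF$ are constant in the chart, and $\tau=\eb/|\eb|$. An upper index $\eta$ indicates that a section is frozen on the leaf of height $\eta$. For instance $\beta_j^\eta(x,y):=\beta_j(x,\eta)$.

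Let $U=\sum u_m\xi^m$ be a compactly supported $\LL$-valued distribution, written in a constant basis $(\xi^m)$ of $\LL$. We set
\[
DU:=\pt\sum H_{u_m}\we\xi^m .
\]
In the chart $H_u=\sum_i(\pt_{y_i}u\,\pt_{x_i}-\pt_{x_i}u\,\pt_{y_i})$. By~\eqref{ham}, $D$ is a second order operator with constant coefficients. We split it as $D_{yy}+D_{xy}+D_{xx}$ according to the derivatives involved. The endomorphisms which occur in $D_{xy}$ preserve the tangent plane to the leaves, so $D_{xy}$ preserves $\FF$.

\subsection{Functions singular along a leaf}

Given a height $\eta$ and a point $(x,y)$, consider the vector $\sum(y_i-\eta_i)\pt_{y_i}$ at the point $(x,\eta)$. Let $z\in\R^n$ be its components along $Je_1,\dots,Je_n$. Thus $z=L(x,\eta)(y-\eta)$ with $L$ smooth. Since the coordinate frame has volume one,
\begin{equation}\label{detL}
|\det L|\,|\eb|=1\qquad\text{at }(x,\eta).
\end{equation}
We set $r:=|z|$ and $\nu:=z/r$. We fix $r_0\le1$ such that $r\le r_0$ implies $|y-\eta|<\varrho$. We also fix a smooth function $\zeta(r)\in[0,1]$, equal to $1$ for $r\le r_0/4$ and to $0$ for $r\ge r_0/2$. Finally we set $\chi(x):=\exp(-1/(\varrho^2-|x|^2))$ in $B$ and $\chi:=0$ outside. Every derivative of $\chi$ is $O(\chi^{1-\eps})$ for every $\eps>0$.

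\begin{definition}
For $m\in\R$, $\OO^m$ is the space of functions $u(x,\eta,z)$ which are smooth for $z\ne0$, vanish for $r\ge r_0$ and satisfy, for all multi-indices $\alpha,\alpha'$ and all $\eps\in(0,1)$,
\[
|\pt_{x,\eta}^\alpha\pt_z^{\alpha'}u|\le C_{\alpha,\alpha',\eps}\,\chi(x)^{1-\eps}\big(1+r^{-m-|\alpha'|-\eps}\big).
\]
We view $u$ as a family $u_\eta(x,y)$ of functions on $X$, extended by zero. The same notation is used for multivector valued functions.
\end{definition}

The following rules are direct consequences of the definition.
\begin{enumerate}[($*$)]
\item In the variables $(x,y,\eta)$, the derivative $\pt_x$ preserves $\OO^m$, while $\pt_y$ and $\pt_\eta$ map it into $\OO^{m+1}$.
\item Multiplication by a smooth function of $(x,y,\eta)$ preserves $\OO^m$. It maps $\OO^m$ into $\OO^{m-1}$ if the function vanishes for $y=\eta$.
\item Elements of $\OO^m$ are integrable if $m<n$. If $m<n-1$, their first distributional derivatives in $(x,y)$ are the pointwise ones.
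\end{enumerate}

The endomorphism which occurs in $D_{yy}(u\beta)$ vanishes on the tangent plane to the leaves and corresponds through $\omega$ to the quadratic form $\nabla_y^2u$. In the unitary frame at $(x,\eta)$ it is therefore $N_{\nabla_z^2u}$. For $u\in\OO^m$ with $m\le n-2$, we deduce
\begin{equation}\label{expansion}
D(u\beta_j^\eta)=N_{\nabla_z^2u}\,\beta_j^\eta+v+w,\qquad v\in\OO^{m+1},\quad w\in\OO^m,
\end{equation}
where $v$ takes values in $\FF$ when $j=1$. The Hessian is understood in the sense of distributions. It has no singular part if $m<n-2$.

Let $\Gamma$ be the fundamental solution of the Laplacian of $\R^n$.

\begin{lemma}\label{lem_poisson}
Let $0\le m<n$ and $g\in\OO^m$. There exists $u\in\OO^{m-2}$ such that $\Delta_zu-g\in\OO^{-1}$.
\end{lemma}

\begin{proof}
We take $u:=\zeta\,(\Gamma*g)$, the convolution being in $z$. It commutes with the derivatives in $(x,\eta)$, so we only estimate those in $z$, and we omit the factor $\chi^{1-\eps}$. We split $g=\sum g_j$ smoothly, with $g_j$ supported in $\{2^{-j-1}\le|z|\le2^{-j+1}\}$. Then
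\[
|\pt_z^\alpha(\Gamma*g_j)|\le
\begin{cases}
C\,2^{j(m-2+|\alpha|+\eps)}&\text{for all }j,\\
C\,2^{j(m+\eps-n)}\,r^{2-n-|\alpha|}&\text{if }2^{-j}<r/4 .
\end{cases}
\]
We take $\eps<n-m$ and sum over $j$, using the first bound when $2^{-j}\ge r/4$. This gives $|\pt_z^\alpha(\Gamma*g)|\le C(1+r^{2-m-|\alpha|-2\eps})$, so $u\in\OO^{m-2}$. The function $\Delta_zu-g$ lies in $\OO^m$ and vanishes for $r<r_0/4$. Hence it lies in $\OO^{-1}$.
\end{proof}

\subsection{Correction of the defect}

\begin{definition}
A \emph{remainder} is a family of fields $R_\eta=v+w+\ov w$, where $v\in\OO^{n-1}$ takes values in $\FF$, $w\in\OO^{n-2}$, and $\ov w$ is continuous on $X\times\ov B$. An \emph{admissible boundary} is a family $\pt W_\eta$, where $W$ is the sum of an element of $\OO^{n-1}$ and of an $(n+1)$-vector field continuous on $X\times\ov B$.
\end{definition}

If $u\in\OO^{n-2}$, then $D(u\beta_j^\eta)$ is an admissible boundary.

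\begin{proposition}\label{prop_GY}
Let $\theta\in C_c^\infty(B)$. There exist admissible boundaries
\[
G_\eta=\leaf\theta\eta+R_\eta,\qquad\qquad
Y_\eta=\chi\zeta\,\big(2\Lambda r^{-t}\tau+r^{-s}\Pi_\nu\big)+R'_\eta,
\]
where $R$ and $R'$ are remainders with values in $\cS$.
\end{proposition}

\begin{proof}
\textit{Step 1. The leading terms.} The function $\theta\zeta\Gamma(z)$ belongs to $\OO^{n-2}$. By~\eqref{detL} we have $\theta\,\delta_0(z)\,\tau^\eta=\leaf\theta\eta$. Hence~\eqref{expansion} and~\eqref{N12} show that $D(\theta\zeta\Gamma\beta_1^\eta)$ is the sum of $\leaf\theta\eta$ and of a remainder with $\ov w=0$.

Next, let
\[
u_1:=\frac{2\Lambda\,\chi\zeta\,r^{2-t}}{(2-t)(n-t)}\in\OO^{t-2},\qquad\qquad u_3:=\frac{\chi\zeta\,r^{2-s}}{s-2}\in\OO^{s-2}.
\]
For $r<r_0/4$ we have $\Delta_zu_1=2\Lambda\chi r^{-t}$ and $\nabla_z^2u_3=-\chi r^{-s}(I-s\,\nu\otimes\nu)$. We use~\eqref{expansion}, \eqref{N12} and~\eqref{Pi}, together with $t-1\le n-1$ and $s-1\le n-2$. They show that $D(u_1\beta_1^\eta+u_3\beta_3^\eta)$ is the sum of $\chi\zeta(2\Lambda r^{-t}\tau^\eta+r^{-s}\Pi^\eta_\nu)$ and of a remainder with $\ov w=0$. We may replace $\tau^\eta$ and $\Pi_\nu^\eta$ by $\tau$ and $\Pi_\nu$. Indeed the resulting errors are a multiple of $\eb$ in $\OO^{t-1}$ and an element of $\OO^{s-1}$.

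In both cases the leading term takes values in $\cS$. So we have an admissible boundary of the required form, except that its defect is a function $g\in\OO^{n-1}$ which need not vanish.\medskip

\noindent\textit{Step 2. Regularization of the defect.} Assume that $g\in\OO^m$ with $0\le m\le n-1$. By Lemma~\ref{lem_poisson} there is $u\in\OO^{m-2}$ with $(n-1)\Delta_zu+g\in\OO^{-1}$. We add $D(u\beta_2^\eta)$ to the boundary. By~\eqref{expansion} and~\eqref{N12}, modulo $\OO^{m-1}$ this term equals
\[
\xi_1\big((\Delta_zu)I-\nabla^2_zu\big),
\]
computed in the frame at $(x,\eta)$. The latter lies in $\OO^m$ and takes values in $\FF$, so we have added a remainder. Its value under $\ImO$ at $(x,\eta)$ is $(n-1)\Delta_zu$. Evaluating $\ImO$ at $(x,y)$ instead changes this by an element of $\OO^{m-1}$. The new defect therefore lies in $\OO^{m-1}$. After $n$ such steps we have $g\in\OO^{-1}$.\medskip

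\noindent\textit{Step 3. Removal of the defect.} An element of $\OO^{-1}$ is Lipschitz in $(x,\eta)$ and H\"older continuous in $z$ with any exponent less than $1$. Thus $\eta\mapsto g_\eta$ is continuous with values in $C^{0,1/2}(X)$. Moreover $\int_Xg_\eta=0$, because this is the value of a boundary on the closed form $\ImO$. Let $u_\eta$ be the solution of $\frac12\Delta u_\eta=g_\eta$ on $X$ with zero mean. By Schauder's estimates, $\eta\mapsto u_\eta$ is continuous with values in $C^{2,1/2}(X)$. We add $\ov w:=\pt(H_{u_\eta}\we\xi_*)$. By~\eqref{laplace} the defect now vanishes.
\end{proof}

\section{Displacement of a leaf}\label{S_move}

We introduce the weights
\[
a_\eta:=1+\chi\zeta r^{-t},\qquad b_\eta:=1+\chi\zeta r^{-s},\qquad P_\eta:=a_\eta\tau+b_\eta\xi_* .
\]
Outside the chart, $a_\eta=b_\eta=1$ and $\tau$ stands for any special Lagrangian $n$-vector. We have $1\le b_\eta\le a_\eta$. Since $t<n$, we also have $\int_Xa_\eta\le C$.

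\begin{lemma}\label{lem_size}
There exists $\gamma>0$ with the following property. Let $u\in\OO^m$, with either $m=n-1$ and $\Theta_\eta:=\sqrt{a_\eta b_\eta}$, or $m=n-2$ and $\Theta_\eta:=b_\eta$. Then
\[
|u_\eta|\le C\,\Theta_\eta^{1-\gamma},\qquad\qquad|u_{\eta'}-u_\eta|\le C|\eta'-\eta|^\gamma\,(\Theta_\eta+\Theta_{\eta'}).
\]
\end{lemma}

\begin{proof}
By~\eqref{st}, in both cases $\Theta_\eta\ge\max(1,\chi\zeta r^{-m-1/12})$. We choose $\gamma$ such that $(1-\gamma)(m+1/12)\ge m+2\gamma$. As $r$ is comparable to $|y-\eta|$, we get
\begin{equation}\label{dominate}
\chi^{1-\gamma}\,|y-\eta|^{-m-2\gamma}\le C\,\Theta_\eta^{1-\gamma}.
\end{equation}
This gives the first estimate. Let $d:=|\eta'-\eta|$. We claim that
\[
|u_{\eta'}-u_\eta|\le Cd^\gamma\chi^{1-\gamma}\big(|y-\eta|^{-m-2\gamma}+|y-\eta'|^{-m-2\gamma}\big).
\]
If $|y-\eta|\ge2d$, this follows from $\pt_\eta u\in\OO^{m+1}$ and the mean value theorem. Otherwise both distances are at most $3d$, and we bound $u_\eta$ and $u_{\eta'}$ separately. We conclude with~\eqref{dominate}.
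\end{proof}

\begin{lemma}\label{lem_absorb}
Let $R$ be a remainder with values in $\cS$ and let $\kappa>0$.
\begin{enumerate}[(i)]
\item There exists $C$ such that $R_\eta\ge-\kappa P_\eta-C\xi_*$.
\item There exists $d>0$ such that $R_{\eta'}-R_\eta\ge-\kappa(P_\eta+P_{\eta'})$ whenever $|\eta'-\eta|\le d$.
\end{enumerate}
Moreover, the boundary $Y_\eta$ of Proposition~\ref{prop_GY} satisfies
\begin{equation}\label{cushion}
Y_\eta\ge cP_\eta-C\xi_*,\qquad\qquad|Y_\eta|\le Ca_\eta .
\end{equation}
\end{lemma}

\begin{proof}
Write $R=v+w+\ov w$. By Lemma~\ref{lem_size}, for $K\ge1$,
\[
|v|\le CK^{-\gamma}\sqrt{(a_\eta+K)(b_\eta+K)},\qquad|w+\ov w|\le CK^{-\gamma}(b_\eta+K).
\]
For $K$ large, Lemma~\ref{lem_cone}(ii) applies with $a=\kappa(a_\eta+K)$ and $b=\kappa(b_\eta+K)$. Since $\tau\le C\xi_*$, this proves (i).

Next we use Lemma~\ref{lem_size}, the Cauchy--Schwarz inequality and the uniform continuity of $\ov w$. As $|\eta'-\eta|\to0$ we have, uniformly on $X$,
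\[
|v_{\eta'}-v_\eta|=o(1)\sqrt{(a_\eta+a_{\eta'})(b_\eta+b_{\eta'})},\qquad
|(w+\ov w)_{\eta'}-(w+\ov w)_\eta|=o(1)\,(b_\eta+b_{\eta'}).
\]
Lemma~\ref{lem_cone}(ii) then yields (ii).

Finally, by Lemma~\ref{lem_cone}(i) and $r^{-s}\le r^{-t}$, the leading term of $Y_\eta$ is bounded below by $\Lambda(a_\eta-1)\tau+c_0(b_\eta-1)\xi_*$. Hence it is bounded below by $2cP_\eta-C\xi_*$ for some $c>0$. We apply (i) to $R'$ with $\kappa=c$. The bound on $|Y_\eta|$ follows from Lemma~\ref{lem_size}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_density}]
We take for $D$ the disc $B\times\{0\}$ of a foliated chart given by Lemma~\ref{lem_chart}. By Lemma~\ref{lem_absorb}, for $C$ large the cycle $G_0+Y_0+C\xi_*$ is the sum of $\leaf\theta0$ and of a positive field bounded by a multiple of $a_0$. This field has mass $O(\delta^{2n-t})=o(\delta^n)$ in any ball of radius $\delta$. So it does not contribute to the density.
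\end{proof}

We can now state the displacement property.

\begin{proposition}\label{prop_move}
Let $\theta\in C_c^\infty(B)$ and $\eps>0$. There exists $d>0$ such that for all heights with $|\eta'-\eta|\le d$,
\[
\leaf\theta{\eta'}-\leaf\theta\eta+E=\pt W,\qquad E\ge-\eps\,\xi_*,\qquad|E|+|W|\le\eps\,(a_\eta+a_{\eta'}).
\]
The values of $E$ and $W$ at $q\in X$ depend continuously on $(q,\eta,\eta')$ as long as $q\notin\ov B\times\{\eta,\eta'\}$.
\end{proposition}

\begin{proof}
For $\kappa>0$ we consider the boundary $G_{\eta'}-G_\eta+\kappa(Y_\eta+Y_{\eta'})$, so that
\[
E=R_{\eta'}-R_\eta+\kappa(Y_\eta+Y_{\eta'}).
\]
By~\eqref{cushion} and Lemma~\ref{lem_absorb}(ii), we have $E\ge-2C\kappa\,\xi_*$ when $d$ is small enough in terms of $\kappa$. The boundaries $G$ and $Y$ are admissible. Hence Lemma~\ref{lem_size} gives $|E|+|W|\le C\kappa(a_\eta+a_{\eta'})$ for $d$ small. The constants do not depend on $\kappa$, and we take $\kappa$ small. The continuity holds by construction.
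\end{proof}

\section{Proof of the main results and the complex case}\label{S_main}

We first treat a current tangent to a single foliation.

\begin{proposition}\label{prop_conc}
Let $\rho\ge0$ be continuous with compact support in the box of a foliated chart, and let $\eps>0$. There exist a finite sum of staircases $S$, a compact null set $K\subset X$, a field $E$ continuous outside $K$, and a current $W$ such that
\[
S-\rho\tau+E=\pt W,\qquad E\ge-\eps\,\xi_*,\qquad\M(E)+\M(W)\le\eps .
\]
\end{proposition}

\begin{proof}
The function $\rho/|\eb|$ can be approximated in $L^1$ from below by finite sums of products $\theta(x)\psi(y)$, with $\theta,\psi\in C_c^\infty(B)$ nonnegative. The error is a positive continuous field of small mass, which we include in $E$. So we may assume that $\rho\tau=\theta\psi\,\eb$. It is enough to prove the estimates with $C\eps$ in place of $\eps$, where $C$ does not depend on $\eps$.\medskip

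\noindent\textit{Step 1. Concentration on finitely many leaves.} Let $d$ be given by Proposition~\ref{prop_move}. Let $\eta\mapsto\hat\eta$ be a Borel map from $\supp\psi$ to a finite subset of $B$, with $|\hat\eta-\eta|\le d$. We apply the proposition to the pairs $(\eta,\hat\eta)$ and integrate against $\psi(\eta)\,d\eta$. Since $\int\psi(\eta)\leaf\theta\eta\,d\eta=\theta\psi\,\eb$, we obtain
\[
\sum_l\leaf{c_l\theta}{\eta_l}-\theta\psi\,\eb+E=\pt W,\qquad E\ge-C\eps\,\xi_*,\qquad\M(E)+\M(W)\le C\eps .
\]
Here the sum is finite and $c_l\ge0$. The field $E$ is continuous outside the discs $\ov B\times\{\eta_l\}$. Indeed, near such a point the integrand is continuous in $q$ for almost every $\eta$. It is also uniformly integrable, being $O(1+|y-\eta|^{-t})$ with $t<n$.\medskip

\noindent\textit{Step 2. From a leaf to a staircase.} We consider one of the sheets $S_0=\leaf{c_l\theta}{\eta_l}$ and use the notation of Section~\ref{S_ex}. Let $\eps'>0$. We choose the steps $h_j$ inductively. They satisfy~\eqref{steps} and keep the heights in a compact subset of $B$. They are also so small that Proposition~\ref{prop_move} applies, with the parameter $4^{-j}\eps'$, to each of the $2^{j-1}$ terms of~\eqref{increment}. This gives
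\[
S_j-S_{j-1}+E_j=\pt W_j,\qquad E_j\ge-2^{-j}\eps'\xi_*,\qquad\M(E_j)+\M(W_j)\le C2^{-j}\eps' .
\]
Let $\mathcal Y$ be the closure of the set of the heights $\eta_\ib$. It lies in a segment, so $\ov B\times\mathcal Y$ is a compact null set. We have $|E_j|\le2^{-j}\eps'\sup_{\eta\in\mathcal Y}a_\eta$. Hence $\sum E_j$ converges locally uniformly outside $\ov B\times\mathcal Y$. Summing over $j$, we find that the staircase $S=\lim S_j$ satisfies
\[
S-S_0+\sum E_j=\pt\sum W_j .
\]
We do this for each sheet, with $\eps'$ small, and add the resulting identities to that of Step~1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
We construct by induction decompositions
\[
T_0+\pt W^j=S^j+\Xi_j,
\]
starting from $W^0=0$, $S^0=0$ and $\Xi_0=T_0$. The current $S^j$ is a finite sum of staircases in foliated charts. The field $\Xi_j$ is continuous outside a compact null set $K_j$, and there it satisfies $\Xi_j\ge c_j\xi_*$ for some $c_j>0$. We set $m:=\ReO(\Xi_j)$, so that $\M(\Xi_j)=\int_Xm$.\medskip

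\noindent\textit{Step 1. Extraction of foliated currents.} Let $p\notin K_j$. By Lemma~\ref{lem_chart} we can write $\frac12\Xi_j(p)$ as a finite sum $\sum_i\lambda_i\tau_i(p)$. Here $\lambda_i>0$, and $\tau_i$ is the unit tangent to the leaves of a foliated chart centered at $p$. The section $\Xi_j-\sum\lambda_i\tau_i-\frac{c_j}3\xi_*$ of $\cS$ is continuous near $p$, and at $p$ it is interior to $\CC$. So in a neighborhood of $p$, contained in the boxes of these charts,
\[
\Xi_j-\sum_i\lambda_i\tau_i\ge\frac{c_j}3\,\xi_*,\qquad\qquad\sum_i\lambda_i\ge\frac m4 .
\]
Let $K'\subset X\setminus K_j$ be compact with $\int_{K'}m\ge\frac12\M(\Xi_j)$. We cover $K'$ by finitely many such neighborhoods. We take nonnegative continuous functions subordinate to this cover, whose sum is at most $1$ and equals $1$ on $K'$. Combining the local inequalities by convexity, we obtain finitely many currents $\rho_l\tau_l$ as in Proposition~\ref{prop_conc} such that
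\[
\Xi_j-\sum_l\rho_l\tau_l\ge\frac{c_j}3\,\xi_*,\qquad\qquad\sum_l\int_X\rho_l\ge\frac18\,\M(\Xi_j).
\]

\noindent\textit{Step 2. The induction.} We apply Proposition~\ref{prop_conc} to each $\rho_l\tau_l$, which gives $S_l$, $E_l$ and $W_l$. We set
\[
S^{j+1}:=S^j+\sum_lS_l,\qquad\Xi_{j+1}:=\Xi_j-\sum_l\rho_l\tau_l+\sum_lE_l,\qquad W^{j+1}:=W^j+\sum_lW_l .
\]
If the parameters in the proposition are small enough, then
\[
\Xi_{j+1}\ge\frac{c_j}6\,\xi_*,\qquad\M(\Xi_{j+1})=\Xi_{j+1}(\ReO)\le\frac9{10}\,\M(\Xi_j),\qquad\M(W^{j+1}-W^j)\le2^{-j-1}\eps .
\]
Moreover $\Xi_{j+1}$ is continuous outside a compact null set.\medskip

\noindent\textit{Step 3. Conclusion.} We have $\M(\Xi_j)\to0$, and $W^j$ converges in mass to some $W$ with $\M(W)\le\eps$. The staircases are positive and $\ReO$ is closed, so $\M(S^j)+\M(\Xi_j)=\M(T_0)$. Therefore $T:=T_0+\pt W$ is a series of staircases whose masses are summable. The charts being analytic, Lemma~\ref{lem_stair} gives (i) and (ii).
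\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro_classes}]
We represent $\alpha\in H$ by a harmonic $n$-vector field $\xi_\alpha$. Since $\omega$ and $\ImO$ are parallel, the contraction of $\xi_\alpha$ with $\omega$ and the function $\ImO(\xi_\alpha)$ are harmonic. Both vanish by the definition of $H$, so $\xi_\alpha$ is a section of $\cS$. By~\eqref{interior}, $\xi_*+\xi_\alpha$ is a strictly positive cycle for $\alpha$ in a neighborhood of $0$ in $H$. We apply Theorem~\ref{thm_main} to the positive multiples of these cycles.
\end{proof}

\subsection{Cycles with complex tangent planes}

Without positivity, the displacement property follows from the classical Green currents.

\begin{proof}[Proof of Theorem~\ref{thm_complex}]
Let $q:=\dim_\C Z-p$. We identify real $(q,q)$-forms with currents of bidimension $(p,p)$. Let $(x,y)\in\C^p\times\C^q$ be a holomorphic chart and let $\Gamma$ now be the fundamental solution of the Laplacian of $\R^{2q}$. For a suitable constant $\kappa$ and a cut-off function $\zeta$ with small support, the form
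\[
g:=\kappa\,\zeta(y)\Gamma(y)\,(dd^c|y|^2)^{q-1}
\]
is such that $dd^cg-\delta_0$ is smooth. The coefficients of $g$ and their first derivatives are integrable. Hence, for $\theta\in C_c^\infty$,
\[
dd^c\big(\theta(x)g(y-\eta)\big)=\leaf\theta\eta+R_\eta,
\]
where $R_\eta$ is a real $(q,q)$-form. Both $R_\eta$ and $d^c(\theta g(\cdot-\eta))$ depend continuously on $\eta$ in $L^1$. Taking differences we get, for $|\eta'-\eta|$ small,
\[
\leaf\theta{\eta'}-\leaf\theta\eta+E=\pt W,\qquad\M(E)+\M(W)\le\eps,
\]
with $E$ an integrable real $(q,q)$-form. We now run the proof of Proposition~\ref{prop_conc}, keeping only the mass estimates. For $\rho\ge0$ continuous with compact support in a box of the chart, it gives a finite sum of staircases $S$ with
\[
S-\rho\,\eb+E=\pt W,\qquad\M(E)+\M(W)\le\eps,\qquad\M(S)\le C\|\rho\|_{L^1}.
\]
By splitting $\rho$ into its positive and negative parts, we may drop the sign condition and allow signs in $S$.

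The space of real $(p,p)$-vectors has a basis made of complex $p$-planes. Using a partition of unity, we can therefore fix finitely many holomorphic charts with the following property. Every continuous real $(q,q)$-form $\Xi$ is a sum $\sum\rho_l\eb_l$ of terms as above, with $\sum\|\rho_l\|_{L^1}\le C\M(\Xi)$. Continuous forms are dense in $L^1$. So for every nonzero integrable real $(q,q)$-form $\Xi$, we can write
\[
\Xi+\pt W=S+\Xi',\qquad\M(S)\le C\,\M(\Xi),\qquad\M(\Xi')\le\tfrac12\M(\Xi),
\]
where $S$ is a finite signed sum of staircases, $\Xi'$ is an integrable real $(q,q)$-form and $\M(W)$ is as small as we wish. We iterate this, starting from $\Xi=T_0$. The result is a series of staircases, convergent in mass, whose sum is $T_0+\pt W$ with $\M(W)\le\eps$. Lemma~\ref{lem_stair} concludes the proof.
\end{proof}

\end{document}
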